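\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness for the Yang-Mills flow]{Non-uniqueness of weak solutions of the Yang-Mills flow on closed manifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Struwe and of Chan and Hong, Struwe's weak solutions of the Yang-Mills flow on a closed four-manifold are unique. We show that uniqueness fails on every closed Riemannian manifold of dimension $n\ge5$, even for smooth irreducible initial values. On any vector bundle of large enough rank (rank $n$ suffices if $n\le 9$), there is a set of smooth connections, dense in the energy space, each of which is the initial value of a continuum of gauge-inequivalent weak solutions. These solutions satisfy the energy identity, and their curvature is singular at only one point of space-time. For the proof we construct asymptotically conical shrinking solutions in all dimensions $n\ge5$, continue them by unstable expanding solutions, and transplant the result into an arbitrary manifold.
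\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a closed connected Riemannian $n$-manifold and $E\to M$ is a real vector bundle of rank $l$ with structure group $SO(l)$. The skew-symmetric endomorphisms of $E$ form the adjoint bundle $Ad\,E$. A connection $D_A=D_{ref}+A$, where $A\in\Omega^1(Ad\,E)$, has the energy
\[
\operatorname{YM}(A)=\int_M|F_A|^2\,dv .
\]
The associated gradient flow, first considered by Atiyah and Bott \cite{AB}, is
\begin{equation}\label{YMF}
\frac{\partial A}{\partial t}=-D_A^*F_A,\qquad A(0)=A_0 .
\end{equation}
Following Struwe \cite{St}, we call $A$ a weak solution on $[0,T_1]$ if
\begin{gather}
A\in C^0([0,T_1];L^2)\cap H^1([0,T_1];L^2),\qquad F_A\in C^0([0,T_1];L^2),\label{W1}\\
\int_0^{T_1}\!\!\int_M\langle\partial_tA,\phi\rangle+\langle F_A,D_A\phi\rangle\,dv\,dt=0\label{W2}
\end{gather}
for all smooth $\phi$ which vanish near $t=0$ and $t=T_1$.

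Up to dimension four, the initial value determines the flow. R\aa de \cite{Ra} treated $n=2,3$. For $n=4$, Struwe \cite{St} constructed weak solutions for all $A_0\in W^{1,2}$. He proved that they are unique if $A_0$ is irreducible, which means
\begin{equation}\label{IRD}
\|\psi\|_{W^{1,2}}\le C\|D_{A_0}\psi\|_{L^2}\quad\text{for all }\psi\in\Omega^0(Ad\,E).
\end{equation}
Waldron \cite{Wa} showed that no singularity forms in finite time. Recently Chan and Hong \cite{CH} removed the hypothesis \eqref{IRD}:

\medskip
\noindent{\bf The uniqueness theorem of Struwe and Chan-Hong.} {\it If $n=4$, then every $A_0\in W^{1,2}$ is the initial value of exactly one of the weak solutions constructed in \cite{St}.}
\medskip

For $n\ge5$, Casey, Chan and Hong \cite{CCH} obtained local solutions for $A_0\in W^{1,n/2}$. But smooth solutions can now blow up, as Naito \cite{Na} and Grotowski \cite{Gr} showed. For $5\le n\le9$ there are self-similar shrinking solutions on $\R^n$ with structure group $SO(n)$, found by Gastel \cite{Ga1} and Weinkove \cite{We}; see \cite{DS,GW} for their stability. For $n\ge10$ this symmetry class contains no such solution, see \cite{BW,DS}. So in higher dimensions the uniqueness problem asks whether the flow is determined after a singular time.

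The closest earlier work is that of Gastel \cite{Ga2}. For $5\le n\le 9$ he found equivariant solutions on $\R^n$ which develop a point singularity and admit any prescribed finite number of smooth continuations. Self-similar solutions are conical at infinity, so they have infinite energy and lie outside the class \eqref{W1}. In dimensions $n\ge10$ one can only multiply these examples by a flat factor. As far as we know, it has remained open whether finite energy weak solutions with smooth initial value on a closed manifold are unique.

In this paper we give a negative answer on every manifold of dimension at least five.

\begin{thm}\label{main}
For each $n\ge5$ there is an integer $l_0(n)$, with $l_0(n)=n$ for $5\le n\le 9$, such that the following holds. Let $(M,g)$ have dimension $n$, let $E$ have rank $l\ge l_0(n)$, and fix $x_0\in M$ and $1\le q<n/2$. Then every smooth connection on $E$ is a limit in $W^{1,q}$ of smooth connections $A_0$ which satisfy \eqref{IRD} and have the following property. There are $0<T<T_1$ and weak solutions $A_s$, $s\in[0,1]$, of \eqref{YMF} on $[0,T_1]$ with $A_s(0)=A_0$ such that:
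\begin{enumerate}
\item[(i)] The $A_s$ coincide for $t\le T$. They are smooth on $M\times[0,T)$ and on $(M\setminus\{x_0\})\times[0,T_1]$. For $t>T$, a time-independent gauge transformation over $M\setminus\{x_0\}$ identifies $A_s$ with a smooth solution on a bundle over all of $M$.
\item[(ii)] We have $|F_{A_s}|\le C(\dist(x,x_0)^2+|t-T|)^{-1}$, and $\sup_M|F_{A_s}|\ge c\,(T-t)^{-1}$ as $t\uparrow T$. For all $t\in[0,T_1]$,
\begin{equation}\label{EI}
\operatorname{YM}(A_s(t))+2\int_0^t\!\!\int_M|\partial_tA_s|^2\,dv\,dt=\operatorname{YM}(A_0).
\end{equation}
\item[(iii)] If $s\ne s'$, there are times $t>T$ arbitrarily close to $T$ at which $A_s(t)$ and $A_{s'}(t)$ are not gauge equivalent.
\end{enumerate}
\end{thm}

The choice $q=2$ is allowed. Thus the space $W^{1,2}$, on which uniqueness holds in dimension four, contains a dense set of smooth counterexamples in all higher dimensions. By (i) and \eqref{W1}, the local energy identity and Hamilton's monotonicity formula \cite{Ha} hold for each $A_s$ on both sides of $T$ and persist across $T$. Hence neither of them selects a solution. The theorem does not cover small structure groups such as $SU(2)$, and it makes no claim about generic smooth initial values.

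Theorem \ref{main} rests on a model solution in Euclidean space. By a \emph{self-similar solution of rank $l$} we mean a pair of smooth $\so(l)$-valued solutions $\bar A^\pm$ of the flow on $\R^n\times\{\pm t>0\}$ with
\begin{equation}\label{SS}
\bar A^\pm_\mu(x,t)=|t|^{-1/2}\bar A^\pm_\mu\big(x/\sqrt{|t|},\pm1\big),\qquad \sum_\mu x^\mu\bar A^\pm_\mu=0,
\end{equation}
together with a smooth map $\sigma:S^{n-1}\to O(l)$. We require that $\bar A^-$ and the gauge transform of $\bar A^+$ by $\sigma(x/|x|)$ join smoothly along $\{t=0,\ x\ne0\}$. The pair is then a single solution $\bar A$ on a bundle over $\R^{n+1}\setminus\{0\}$. We call $\bar A$ \emph{unstable} if the linearization $L_+$ at $\bar A^+$, defined in \eqref{Lpm} below, has an eigenvalue at most $-1$.

\begin{thm}\label{model}
For every $n\ge5$ and $l\ge l_0(n)$ there is an unstable self-similar solution of rank $l$ on $\R^{n+1}\setminus\{0\}$ which is not flat for $t<0$.
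\end{thm}

For $5\le n\le9$ our profiles are of the kind studied in \cite{Ga1,Ga2}, and the point is their instability. The case $n\ge 10$ needs two further ideas. First, we replace the tangent bundle of $S^{n-1}$ by the bundle of trace-free symmetric tensors of degree at most $k$. For large $k$, two flat connections on it can be joined across a thin spherical wall of energy $O(k^3)$, while every non-flat invariant Yang-Mills cone has energy of order at least $k^4$. The mountain pass theorem then yields a smooth shrinking solution. Second, the expanding solution which continues it becomes unstable in a high tensor power of the bundle. This is a non-abelian form of the instability of a constant colour-magnetic field, due to Nielsen and Olesen \cite{NO}.

To pass from Theorem \ref{model} to Theorem \ref{main}, we invert the linearized flow in a full space-time neighbourhood of the singular point. The inverse is built so that its values for $t<0$ depend only on the data for $t<0$. An unstable mode can then be added after the singular time without changing the past. That an unstable expander should cause non-uniqueness is the idea of Jia and \v Sver\'ak \cite{JS} for the Navier-Stokes equations; see also \cite{ABC}. Continuations of shrinkers by expanders were studied for harmonic maps in \cite{BB,GGM} and for the Ricci flow in \cite{AK}. Shrinkers were realized in closed Ricci flows and mean curvature flows in \cite{Sto,LZ}.

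Section 2 collects the preliminary results. In Section 3 we prove Theorem \ref{model}. Section 4 contains the linear theory and the construction on $M$, and Section 5 the proof of Theorem \ref{main}.

\medskip
\noindent{\bf AI Disclosure:} This paper was written by an AI model. Its proofs have not been refereed or formally verified.

\section{Preliminary results}

From now on $n\ge5$. We use the Hilbert-Schmidt norm on $Ad\,E$ and put $|F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2$. The symbol $\#$ stands for multilinear maps with bounded coefficients. Gauge transformations act by $D_{u(A)}=u\circ D_A\circ u^{-1}$. We use the $L^p$ and Schauder estimates for parabolic systems \cite{LSU} without comment.

Let $A^0(t)$ be a family of connections, with covariant derivative $\nabla$, curvature $F$ and error $e=\partial_tA^0+D_{A^0}^*F$. For $B=A^0+a$ consider the gauge-fixed flow
\begin{equation}\label{DT}
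\partial_tB+D_B^*F_B+D_B\psi=0,\qquad\psi=D_{A^0}^*a .
\end{equation}
If $\partial_tu=-u\psi$, then $u(B)$ solves \eqref{YMF}. By the Weitzenb\"ock formula, \eqref{DT} is equivalent to
\begin{equation}\label{DT2}
\cP a=-e+\cN(a),\qquad \cP=\partial_t+\nabla^*\nabla+2\cF+\operatorname{Ric},
\end{equation}
where $(\cF a)_\nu=\sum_\mu[F_{\mu\nu},a_\mu]$ and $\cN(a)=a\#\nabla a+a\#a\#a$.

Let $\bar\cP$ be this operator for a self-similar solution $\bar A$. For $\pm t>0$ put
\[
y=x/\sqrt{|t|},\qquad\tau=\pm\log|t|,\qquad a(x,t)=|t|^{-1/2}b(y,\tau).
\]
In both cases $\tau$ increases with $t$. By \eqref{SS} we have $\bar\cP a=|t|^{-3/2}(\partial_\tau+L_\pm)b$, where
\begin{equation}\label{Lpm}
L_\pm=\nabla^*\nabla\mp\tfrac12(y\cdot\nabla+1)+2\cF
\end{equation}
is formed with the connection $\bar A^\pm(\cdot,\pm1)$. Let $\|\cdot\|_\pm$ be the norm of $L^2(e^{\pm|y|^2/4}dy)$. An integration by parts gives
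\begin{equation}\label{osc}
\|\nabla b\|_\pm^2=\int\big|\nabla(e^{\pm|y|^2/8}b)\big|^2dy+\int\Big(\frac{|y|^2}{16}\pm\frac n4\Big)|b|^2e^{\pm|y|^2/4}dy .
\end{equation}
Since $\cF$ is bounded and symmetric, $L_\pm$ is self-adjoint in this space, bounded below, and has compact resolvent.

Next we describe our equivariant connections. Put $d=n-1$ and fix $k\ge1$. Let $H_j$ be the space of real harmonic polynomials of degree $j$ in $\xi\in\R^d$, and let $V=H_0\oplus\dots\oplus H_k$. We use the inner product on polynomials for which $\partial_\mu$ is adjoint to multiplication by $\xi_\mu$. The adjoint of $\partial_\mu:H_{j+1}\to H_j$ is then
\[
Z_\mu f=\xi_\mu f-\frac{|\xi|^2}{2j+d-2}\,\partial_\mu f,\qquad f\in H_j .
\]
The $Z_\mu$ commute. With $J_{\mu\nu}=\xi_\mu\partial_\nu-\xi_\nu\partial_\mu$, we have on $H_j$
\begin{equation}\label{comm}
Z_\mu\partial_\nu-Z_\nu\partial_\mu=J_{\mu\nu},\qquad
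\partial_\mu Z_\nu-\partial_\nu Z_\mu=-\frac{2j+d}{2j+d-2}J_{\mu\nu}.
\end{equation}
Put $\Lambda_j=(k+1-j)(k+j+d-2)$, so that $\Lambda_j-\Lambda_{j+1}=2j+d-2$ and $\Lambda_{k+1}=0$. For $w\in\R^k$ define
\[
\Gamma_\mu(w)=\sum_{j=1}^kw_j\Big(\frac{\Lambda_j}{2j+d-2}\Big)^{1/2}\big(Z_\mu|_{H_{j-1}}-\partial_\mu|_{H_j}\big)\in\so(V).
\]
We give $\R^k$ the Euclidean norm $|w|^2=\sum_\mu|\Gamma_\mu(w)|^2$. The first coordinate vector has squared length $2\Lambda_1$.

The representation $V$ of $O(d)$ defines a tensor bundle over the unit sphere $S^d$. Its Levi-Civita connection $\nabla^S$ has curvature $J_{\mu\nu}$ in an orthonormal frame, and $\Gamma(w)$ is a parallel one-form with values in its skew endomorphisms. By \eqref{comm}, the curvature of $\nabla^S+\Gamma(w)$ preserves each $H_j$, vanishes on $H_0$, and for $j\ge1$ equals
\begin{equation}\label{curv}
J_{\mu\nu}+[\Gamma_\mu(w),\Gamma_\nu(w)]=\frac{\zeta_j-\zeta_{j+1}}{2j+d-2}\,J_{\mu\nu}\quad\text{on }H_j .
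\end{equation}
Here $\zeta_j=\Lambda_j(1-w_j^2)$ and $\zeta_{k+1}=0$. Half of its squared norm is
\begin{equation}\label{U}
U(w)=\frac12\sum_{j=1}^k\frac{j(j+d-2)\dim H_j}{(2j+d-2)^2}\,(\zeta_j-\zeta_{j+1})^2 .
\end{equation}
We call the points of $\{\pm1\}^k$ \emph{vacua}.

\begin{lem}\label{pot}
The vacua are the zeros of $U$, and they are nondegenerate minima. The function $U$ has finitely many critical points, and $\langle\nabla U(w),w\rangle>0$ for large $|w|$. At each critical point other than a vacuum, $U\ge k^4/(4d)$.
\end{lem}

\begin{proof}
The function $U$ is a positive definite quadratic form in the numbers $1-w_j^2$. This gives the claims about the vacua and about large $|w|$. It also shows that $U$ is strictly convex as a function of $(w_j^2)$. Hence $(w_j^2)$ is determined at a critical point by the set of indices with $w_j=0$. If this set is empty, the point is a vacuum.

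Suppose that $w_i=0$. Then $\zeta_i=\Lambda_i\ge k(k+1-i)$. Since $d\ge4$, we have $\dim H_j\ge j(j+1)$. Also $j(j+d-2)\ge(2j+d-2)^2/(2d)$. By \eqref{U} and the Cauchy-Schwarz inequality,
\[
\zeta_i^2\le4d\,U(w)\sum_{j=i}^k\frac1{j(j+1)}=4d\,U(w)\,\frac{k+1-i}{i(k+1)} .
\]
Therefore $4d\,U(w)\ge k^2(k+1)\,i\,(k+1-i)\ge k^4$.
\end{proof}

Pull the bundle back to $\R^n\setminus\{0\}$ and put $r=|x|$. A function $w(r)$ defines the $O(n)$-invariant connection $A_w=\nabla^S+\Gamma(w(r))$. The radial components of its curvature are $r^{-1}\Gamma_\mu(w')$, so
\[
|F_{A_w}|^2=r^{-2}|w'|^2+2r^{-4}U(w).
\]
The $H_j$ are inequivalent absolutely irreducible representations of $O(d)$. Moreover $H_i$ occurs in $\R^d\otimes H_j$ only if $|i-j|=1$, and then once. Thus the adjoint bundle has no nonzero invariant section, and its invariant one-forms are exactly the forms $\Gamma(\eta(r))$. In particular these forms are coclosed for every invariant connection, and $D^*F$ is one of them. Computing the first variation of the energy, we see that \eqref{YMF} reduces to
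\begin{equation}\label{red}
\partial_tw=w''+\frac{n-3}rw'-\frac{\nabla U(w)}{r^2}.
\end{equation}
The function $w(r/\sqrt{|t|})$ solves \eqref{red} for $\pm t>0$ if and only if
\begin{equation}\label{prof}
(\omega_\pm w')'=\omega_\pm r^{-2}\nabla U(w),\qquad\omega_\pm=r^{n-3}e^{\pm r^2/4}.
\end{equation}
A bounded solution of \eqref{prof} on $(0,\infty)$ is called an \emph{expanding} $(+)$ or \emph{shrinking} $(-)$ \emph{profile}. For any solution,
\begin{equation}\label{ham}
\Theta=\tfrac12r^2|w'|^2-U(w)\quad\text{satisfies}\quad\Theta'=-\big(n-4\pm\tfrac12r^2\big)\,r|w'|^2 .
\end{equation}

\begin{lem}\label{ode}
Let $w$ be a profile.
\begin{enumerate}
\item[(a)] We have $|w'|\le C\min(r^{-1},r^{-3})$, where $C$ depends only on $n$, $k$ and $\sup|w|$. The limits $w(0)$ and $w(\infty)$ exist, and $w(0)$ is a critical point of $U$. Moreover $\Theta(0)=-U(w(0))$ and $\Theta(\infty)=-U(w(\infty))$.
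\item[(b)] If $w$ is shrinking and $\nabla U(w(\infty))=0$, then $w$ is constant.
\item[(c)] If $w(0)$ is a vacuum $v$, then $A_w$ extends smoothly over the origin in a frame which is parallel for the flat connection $A_v$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $w$ is bounded, $\omega_\pm w'\to0$ as $r\to0$, and $\omega_-w'\to0$ as $r\to\infty$ in the shrinking case. Integrating \eqref{prof} from these ends gives the bound for $w'$. Hence $w(\infty)$ exists and $\Theta$ is bounded. Let a dot denote $r\partial_r$. By \eqref{ham}, $\int_0^1|\dot w|^2dr/r<\infty$. By \eqref{prof}, the higher dotted derivatives are bounded on $(0,1]$. So $\dot w$ and $\ddot w$ tend to zero as $r\to0$, and therefore so does $\nabla U(w)$. The critical set is finite, so $w(0)$ exists.

(b) Put $\phi(r)=\sup_{[r,\infty)}|w-w(\infty)|$. Integration from infinity gives $|w'(r)|\le Cr^{-3}\phi(r)$, so $\phi(r)\le Cr^{-2}\phi(r)$. Thus $w$ is constant for large $r$, and hence for all $r$.

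(c) For small $r$ the function $f=|w-v|^2$ satisfies $\ddot f+(n-4\pm r^2/2)\dot f\ge cf$ with $c>0$. The maximum principle gives $|w-v|\le Cr^\epsilon$ for some $\epsilon>0$, and then $r|w'|\le Cr^\epsilon$ by \eqref{prof}. In the stated frame, the connection form $\alpha=\Gamma(w-v)$ is coclosed and satisfies $|\alpha|+r|\partial\alpha|\le Cr^{\epsilon-1}$. So the equation for the profile reads
\[
-\Delta\alpha=\alpha\#\partial\alpha+\alpha\#\alpha\#\alpha\pm\tfrac12(y\cdot\partial+1)\alpha .
\]
It holds across the origin in the sense of distributions. Near the origin the right side lies in $L^p$ for some $p>n/3$. This is a subcritical exponent, so elliptic bootstrapping shows that $\alpha$ is smooth.
\end{proof}

We call a profile \emph{regular} if $w(0)$ is a vacuum.

\begin{lem}\label{join}
A regular shrinking profile $w_-$ and a regular expanding profile $w_+$ with $w_-(\infty)=w_+(\infty)$ define a self-similar solution of rank $\dim V$.
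\end{lem}

\begin{proof}
The function $w_\pm(r/\sqrt{|t|})$ extends continuously to $\{r>0\}\times\R$. It is a bounded weak solution of \eqref{red} there, so it is smooth. Let $\bar A^\pm$ be the connection forms in the frames of Lemma \ref{ode}(c). These frames do not depend on $r$, and we let $\sigma$ be the transition function between them.
\end{proof}

Finally, we recall two minimax theorems. Let $I$ be a $C^1$ function on a Hilbert space which satisfies the Palais-Smale condition.

\smallskip
\noindent{\bf Mountain pass theorem} \cite{AR}. {\it Let $c$ be the infimum, over all paths from $v$ to $v'$, of the maximum of $I$ on the path. If $c>\max(I(v),I(v'))$, then $c$ is a critical value.}

\smallskip
\noindent{\bf Clark's theorem} \cite{Cl,He}. {\it Let $I$ be even and bounded below. Suppose that for every $j$ there is a sphere about $0$ in a $j$-dimensional subspace on which $I<I(0)$. Then $I$ has a sequence of critical values which are less than $I(0)$ and converge to $I(0)$.}

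\section{Existence of unstable self-similar solutions}

Choose $R_0$ such that $\{|w|\le R_0\}$ contains $[-1,1]^k$ and $\langle\nabla U(w),w\rangle>0$ for $|w|\ge R_0$. Let $\tilde U$ be the composition of $U$ with a smooth function of positive derivative, chosen so that $\tilde U=U$ for $|w|\le R_0$ and $\tilde U=U^{1/4}+\text{const}$ for large $|w|$. Then $\tilde U$ grows linearly, $\nabla\tilde U$ is bounded, and $\langle\nabla\tilde U(w),w\rangle>0$ for $|w|\ge R_0$. Define
\[
I(w)=\int_0^\infty\Big(\frac12|w'|^2+\frac{\tilde U(w)}{r^2}\Big)\omega_-\,dr
\]
on the Hilbert space with squared norm $\int_0^\infty(|w'|^2+r^{-2}|w|^2)\,\omega_-\,dr$.

\begin{lem}\label{PS}
The functional $I$ is $C^1$ and satisfies the Palais-Smale condition. Its critical points are shrinking profiles with $|w|\le R_0$.
\end{lem}

\begin{proof}
The measure $r^{-2}\omega_-dr$ is finite, because $n\ge5$. Hence $I$ is $C^1$. Hardy's inequality gives
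\begin{equation}\label{hardy}
\int_0^\infty r^{-2}|w-w(1)|^2\omega_-\,dr\le C\int_0^\infty|w'|^2\omega_-\,dr .
\end{equation}
As $\tilde U$ grows linearly, the sublevel sets of $I$ are bounded. So a Palais-Smale sequence $w_i$ has a subsequence which converges to some $w$ weakly, locally uniformly, and in $L^1(r^{-2}\omega_-dr)$. From $I'(w_i)(w_i-w)\to0$ we get $\int|w_i'-w'|^2\omega_-\to0$. By \eqref{hardy} the convergence is strong.

If $w$ is critical, test the equation with $(|w|-R_0)_+w/|w|$. Both terms are nonnegative, and the potential term is positive unless $|w|\le R_0$.
\end{proof}

\begin{lem}\label{large}
If $k$ is large enough in terms of $n$, there are regular profiles $w_-$ and $w_+$ such that $w_-(\infty)=w_+(\infty)$ and $U(w_\pm(\infty))>0$.
\end{lem}

\begin{proof}
Consider paths from the constant $v=(1,1,\dots,1)$ to the constant $v'=(-1,1,\dots,1)$. Each of them contains a function with $w_1(1)=0$. On such functions $I$ has a positive lower bound, since a sequence with $I\to0$ subconverges locally uniformly to a vacuum. So the mountain pass level $c$ is positive.

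For an upper bound we use the path
\[
w_1=\tanh\big(k\log(r/\varrho)\big),\qquad w_2=\dots=w_k=1,\qquad0<\varrho<\infty .
\]
It converges to $v$ as $\varrho\to0$ and to $v'$ as $\varrho\to\infty$. Along it, $|w'|^2=2\Lambda_1(w_1')^2$ and $U(w)\le\Lambda_1^2(1-w_1^2)^2$. Since $\Lambda_1\le dk^2$ and $r^{n-4}e^{-r^2/4}$ is bounded,
\[
I(w)\le C(n)\,k^4\int_0^\infty\cosh^{-4}\big(k\log(r/\varrho)\big)\frac{dr}r\le C(n)\,k^3 .
\]
Thus there is a shrinking profile $w_-$ with $0<I(w_-)\le C(n)k^3$.

Put $r_*=\sqrt{2(n-4)}$. By \eqref{ham}, $\Theta$ decreases on $(0,r_*)$ and increases on $(r_*,\infty)$. Since $U\ge-\Theta$, Lemma \ref{ode}(a) gives $U(w_-)\ge U(w_-(0))$ on the first interval and $U(w_-)\ge U(w_-(\infty))$ on the second. For large $k$ it follows that
\begin{equation}\label{below}
U(w_-(0))+U(w_-(\infty))\le C(n)k^3<k^4/(4d).
\end{equation}
By Lemma \ref{pot}, $w_-$ is regular. It is not constant, because $I(w_-)>0$. So $U(w_-(\infty))>0$ by Lemma \ref{ode}(b).

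For $R>1$, minimize $\int_0^R(\frac12|w'|^2+r^{-2}\tilde U(w))\,\omega_+\,dr$ subject to $w(R)=w_-(\infty)$. A minimizer exists. As in Lemma \ref{PS}, it satisfies $|w|\le R_0$ and solves \eqref{prof}. The derivative bound of Lemma \ref{ode}(a) holds on $(0,R]$ uniformly in $R$. Moreover, \eqref{ham} gives $\Theta(r)\ge\Theta(R)\ge-U(w_-(\infty))$. Letting $R\to\infty$ along a subsequence, we obtain an expanding profile $w_+$ with
\[
w_+(\infty)=w_-(\infty),\qquad U(w_+(0))=-\Theta(0)\le U(w_-(\infty)).
\]
By \eqref{below} and Lemma \ref{pot}, $w_+$ is regular.
\end{proof}

A solution of \eqref{YMF} induces a solution on every associated bundle. We use this to create an instability.

\begin{lem}\label{tensor}
Let $\bar A$ be the self-similar solution given by Lemmas \ref{large} and \ref{join}. Let $W=(V\otimes\C)^{\otimes N}$, regarded as a real Euclidean space. If $N$ is large, the solution induced by $\bar A$ on $\R\oplus W$ is unstable.
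\end{lem}

\begin{proof}
Choose $y_0$ on the $n$-th axis with $U(w_+(|y_0|))>0$. By \eqref{curv}, there is $j\ge1$ such that the tangential components of $F(y_0)$ act on $H_j$ by a nonzero multiple of $J_{\mu\nu}$. The radial components map $H_j$ into its orthogonal complement. Let $\theta\in V\otimes\C$ be the unit vector proportional to $(\xi_1+i\xi_2)^j$. Then $J_{12}\theta=ij\theta$, and $J_{\mu\nu}\theta\perp\theta$ for $\{\mu,\nu\}\ne\{1,2\}$. Therefore
\begin{equation}\label{simple}
\langle F(y_0)\theta,\theta\rangle=i\kappa\,dy^1\wedge dy^2\quad\text{for some real }\kappa\ne0 .
\end{equation}

Put $z=y-y_0$ and trivialize the bundle by parallel transport along rays from $y_0$. The connection form is then $A_\nu=\frac12\sum_\mu z^\mu F_{\mu\nu}(y_0)+O(|z|^2)$. The space $W$ is an invariant summand of $\so(\R\oplus W)=W\oplus\so(W)$, so we may test $L_+$ with $W$-valued one-forms. For a nonzero real $\Psi\in C_0^\infty(\R^n)$ let
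\[
b=\Psi(\sqrt Nz)\;\varepsilon\otimes\theta^{\otimes N},\qquad\varepsilon=(dy^1\pm i\,dy^2)/\sqrt2 .
\]
For $S\in\so(V)$ acting on $W$ we have
\[
\langle S\theta^{\otimes N},\theta^{\otimes N}\rangle=N\langle S\theta,\theta\rangle,\qquad
|S\theta^{\otimes N}|^2=N(N-1)|\langle S\theta,\theta\rangle|^2+N|S\theta|^2 .
\]
On the support of $b$ we have $|z|\le CN^{-1/2}$. By \eqref{simple}, for one choice of the sign in $\varepsilon$,
\[
2\langle\cF b,b\rangle=\big(-2N|\kappa|+O(N^{1/2})\big)|b|^2 .
\]
Since $\Psi$ is real and $A_\nu$ is skew, we also get
\[
|\nabla b|^2=N|\nabla\Psi|^2+\Big(\frac{N^2\kappa^2}4(z_1^2+z_2^2)+O(N^{1/2})\Big)\Psi^2,
\]
with $\Psi$ and $\nabla\Psi$ evaluated at $\sqrt Nz$. The weight $e^{|y|^2/4}$ is asymptotically constant on the support of $b$. Hence
\[
\lim_{N\to\infty}\frac{\langle L_+b,b\rangle_+}{N\|b\|_+^2}
=\frac{\int|\nabla\Psi|^2+\frac14\kappa^2(z_1^2+z_2^2)\Psi^2\,dz}{\int\Psi^2\,dz}-2|\kappa| .
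\]
The infimum of the quotient on the right is $|\kappa|$, the lowest eigenvalue of a harmonic oscillator in the plane. So the limit is negative for a suitable $\Psi$. Thus the lowest eigenvalue of $L_+$ tends to $-\infty$ as $N\to\infty$.
\end{proof}

In low dimensions the rank $n$ is already enough.

\begin{lem}\label{low}
If $5\le n\le9$, there is an unstable self-similar solution of rank $n$ whose shrinking profile is not constant.
\end{lem}

\begin{proof}
Take $k=1$, so that $\dim V=n$. Up to a common positive factor, the norm $|w|^2$ is $w^2$ and the potential is $U(w)=\frac{n-2}4(1-w^2)^2$. The profile equation becomes
\begin{equation}\label{scal}
w''+\Big(\frac{n-3}r\pm\frac r2\Big)w'+\frac{n-2}{r^2}\,w(1-w^2)=0 .
\end{equation}
For $5\le n\le9$, the number $n-2$ exceeds the sharp Hardy constant $(n-4)^2/4$. So there is $\eta_0\in C_0^\infty(0,\infty)$ such that, for $\eta=\eta_0(r/\epsilon)$ and both signs,
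\begin{equation}\label{neg}
\frac{\int\big((\eta')^2-(n-2)r^{-2}\eta^2\big)\omega_\pm\,dr}{\int\eta^2\omega_\pm\,dr}\longrightarrow-\infty\quad\text{as }\epsilon\to0 .
\end{equation}

{\it Shrinking profiles.} Taking such functions with disjoint supports, we see that Clark's theorem applies to $I$. It gives nonzero critical points $w_i$ with $I(w_i)\to I(0)$. Testing the equation with $w_i$ yields
\[
I(0)-I(w_i)=\frac{n-2}4\int_0^\infty r^{-2}w_i^4\,\omega_-\,dr .
\]
With the uniform derivative bound of Lemma \ref{ode}(a), this implies $w_i(\infty)\to0$. By Lemma \ref{ode}(b), $w_i(\infty)\ne0$. If $w_i(0)=0$, then \eqref{ham} would give $U(w_i)\ge U(0)$ for small $r$, and so $w_i\equiv0$. Hence $w_i$ is regular, and it is not constant for large $i$.

{\it Expanding profiles.} Substituting $w=1-r^2\phi$ in \eqref{scal} gives
\[
\phi''+\Big(\frac{n+1}r+\frac r2\Big)\phi'+\phi+(n-2)(3\phi^2-r^2\phi^3)=0 .
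\]
Let $w_\alpha$ correspond to the solution with $\phi(0)=\alpha$ and $\phi'(0)=0$. For $\alpha>0$, \eqref{ham} gives $\Theta<0$, so $|w_\alpha|<1$ for all $r>0$. Thus $w_\alpha$ is a regular profile.

The function $\beta(\alpha)=w_\alpha(\infty)$ is real analytic on $[0,\infty)$. Indeed, $w_\alpha$ is holomorphic in $\alpha$ on bounded intervals of $r$. For complex $\alpha$ near a given real value, the bound $|w_\alpha'|\le Cr^{-3}$ holds as long as $|w_\alpha|\le2$, and hence for all large $r$. So the limit $r\to\infty$ is uniform. Since $\beta(0)=1$, the zeros of $\beta$ are isolated.

As $\alpha\to\infty$, the functions $w_\alpha(r/\sqrt\alpha)$ converge in $C^1_{loc}$ to the solution $w=1-r^2+\cdots$ of
\[
\ddot w+(n-4)\dot w+(n-2)w(1-w^2)=0,
\]
where the dot is $r\partial_r$. This is a damped motion confined to $|w|<1$, so $(w,\dot w)\to0$ as $r\to\infty$. For $w_\alpha$, the quantity $\Theta+U(0)$ is nonincreasing in $r$ and at least $\frac{n-2}4w_\alpha^2$. It follows that $w_\alpha\to0$ uniformly on $[r_1,\infty)$ for every $r_1>0$. In particular $\beta(\alpha)\to0$.

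The form $b=\Gamma(\eta)$ is coclosed. So the Rayleigh quotient of $L_+$ at $b$, for the profile $\pm w_\alpha$, is the quotient in \eqref{neg} with $n-2$ replaced by $(n-2)(1-3w_\alpha^2)$. Hence there is $\alpha_0$ such that $L_+$ has an eigenvalue at most $-1$ whenever $\alpha\ge\alpha_0$. The values $\pm\beta(\alpha)$ with $\alpha\ge\alpha_0$ include all sufficiently small nonzero numbers. In particular they include $w_i(\infty)$ for large $i$, and we conclude by Lemma \ref{join}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
For $5\le n\le9$ use Lemma \ref{low}. For $n\ge10$ use Lemma \ref{tensor}, with $l_0(n)=1+\dim_\R W$. Adding a trivial summand preserves instability, which gives all larger ranks.
\end{proof}

\section{A linear parabolic theorem and existence of solutions through a singularity}

Fix a solution $\bar A$ as in Theorem \ref{model}, and put $\rho=(|x|^2+|t|)^{1/2}$. By homogeneity, $|\nabla^jF_{\bar A}|\le C_j\rho^{-2-j}$. Fix $p>n+2$, and fix $\gamma\in(0,1)$ such that $\mp\gamma/2$ is not an eigenvalue of $L_\pm$. Let $X$ and $Y$ be the Banach spaces of one-forms with the norms
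\begin{align*}
\|f\|_Y&=\sup_{R>0}R^{3-\gamma}\Big(R^{-n-2}\int_{R<\rho<2R}|f|^p\Big)^{1/p},\\
\|a\|_X&=\sup\big(\rho^{1-\gamma}|a|+\rho^{2-\gamma}|\nabla a|\big)+\|\nabla^2a\|_Y+\|\partial_ta\|_Y .
\end{align*}
We call a linear operator \emph{causal} if its output for $t<0$ depends only on its input for $t<0$.

By Kato's inequality, there is $C_0$ such that, for any locally bounded function $m$, the equation $(\bar\cP+m)a=f$ implies
\begin{equation}\label{kato}
(\partial_t-\Delta-C_0\rho^{-2}+m)|a|\le|f| .
\end{equation}
We construct barriers for this inequality. Let $K$ be large and $\Omega=\{|x|^2\ge K|t|\}$. For $\beta\in\{0,\gamma,1\}$, let $h_\beta$ be a smooth positive function on $\R^{n+1}\setminus\{0\}$, parabolically homogeneous of degree $\beta-1$, with
\[
h_\beta=|x|^{\beta-1}\big(2+Kt/|x|^2\big)\quad\text{on }\Omega .
\]
On $\Omega$ we have $\partial_th_\beta=K|x|^{\beta-3}$ and $|\Delta h_\beta|+C_0\rho^{-2}h_\beta\le C|x|^{\beta-3}$, with $C$ independent of $K$. Fix $K\ge C+1$ such that also $K/16\ge n/4+C_0+2$. Let $m=0$ on $\Omega$ and $m=\Lambda\rho^{-2}$ off $\Omega$. By homogeneity, for a large constant $\Lambda$,
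\begin{equation}\label{barrier}
(\partial_t-\Delta-C_0\rho^{-2}+m)h_\beta\ge\rho^{\beta-3}\quad\text{on }\R^{n+1}\setminus\{0\}.
\end{equation}

\begin{lem}\label{massive}
If $|f|\le\rho^{\gamma-3}$, then $(\bar\cP+m)a=f$ has a unique solution $a=\mathcal Rf$ on $\R^{n+1}\setminus\{0\}$ with $a=O(\rho^{\gamma-1})$. It satisfies $|a|\le h_\gamma$. Uniqueness also holds on $\{t<0\}$, so $\mathcal R$ is causal.
\end{lem}

\begin{proof}
Solve the equation in $\{|x|<\epsilon^{-1},|t|<\epsilon^{-2}\}\setminus\{|x|\le\epsilon,|t|\le\epsilon^2\}$ with zero data on the parabolic boundary. This amounts to three successive Dirichlet problems on cylinders. By \eqref{kato}, \eqref{barrier} and the maximum principle, $|a|\le h_\gamma$. Interior estimates allow us to let $\epsilon\to0$.

Suppose that $f=0$ and $a=O(\rho^{\gamma-1})$. For any $\epsilon>0$, the inequality $|a|\le\epsilon(h_0+h_1)$ holds where $\rho$ is very small or very large. By the maximum principle it holds everywhere, so $a=0$. The same argument applies on $\{t<0\}$.
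\end{proof}

\begin{lem}\label{spectral}
Let $f$ be defined on $\{\pm t>0\}$, with $|f|\le\rho^{\gamma-3}$ and $f=0$ on $\Omega$. Then $\bar\cP a=f$ has a solution on $\{\pm t>0\}$ with $|a|\le C\rho^{\gamma-1}$, depending linearly on $f$. For the sign $+$, the extension of $a$ by zero is a solution across $\{t=0,\ x\ne0\}$.
\end{lem}

\begin{proof}
In similarity variables the equation is $\partial_\tau b+L_\pm b=\hat f$ for $\tau\in\R$. Here $\hat f$ is supported in $\{|y|^2\le K\}$ and $|\hat f|\le e^{\pm\gamma\tau/2}$. Apply Duhamel's formula from $\tau=-\infty$ on the eigenspaces where $L_\pm\pm\gamma/2$ is positive. Apply it from $\tau=+\infty$ on the finitely many eigenspaces where this operator is negative. By the choice of $\gamma$, this gives a solution with
\begin{equation}\label{gauss}
\|b(\tau)\|_\pm\le Ce^{\pm\gamma\tau/2}.
\end{equation}
Interior estimates then give $|a|\le C_1h_\gamma$ on $\{|x|^2\le2K|t|\}$.

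Put $z=|t|^{1/2}(|a|-C_1h_\gamma)_+$. As a function of $(y,\tau)$, it satisfies $0\le z\le|b|$ and vanishes for $|y|^2\le2K$. Since $f$ and $m$ vanish on $\Omega$, \eqref{kato} and \eqref{barrier} give
\[
\partial_\tau z\le\Delta z\pm\tfrac12(y\cdot\nabla+1)z+C_0z .
\]
Multiply by $ze^{\pm|y|^2/4}$ and integrate, using a cut-off in $y$ which is then removed. By \eqref{osc} and the choice of $K$, we obtain $\frac d{d\tau}\|z\|_\pm^2\le-2\|z\|_\pm^2$. With \eqref{gauss}, this yields
\[
\|z(\tau)\|_\pm\le Ce^{-(\tau-\tau')}e^{\pm\gamma\tau'/2}\longrightarrow0\quad\text{as }\tau'\to-\infty .
\]
Hence $|a|\le C_1h_\gamma$ everywhere. For the sign $+$, \eqref{gauss} shows that $a(t)\to0$ in $L^2(\R^n)$ as $t\downarrow0$. This proves the last claim.
\end{proof}

\begin{thm}\label{euclid}
There is a bounded causal operator $\bar\cG:Y\to X$ with $\bar\cP\bar\cG=1$.
\end{thm}

\begin{proof}
By interior estimates and the Sobolev embedding, it suffices to find, linearly and causally, a solution of $\bar\cP a=f$ with $|a|\le C\|f\|_Y\rho^{\gamma-1}$.

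First we reduce to a pointwise bound on $f$. Cover $\R^{n+1}\setminus\{0\}$ by cylinders $Q_i$ which are the dyadic parabolic dilates of finitely many cylinders. Choose them so that the doubled cylinders $2Q_i$ have closures avoiding the origin. Write $f=\sum f_i$ with $f_i$ supported in $Q_i$ and $|f_i|\le|f|$, using a fixed partition. Solve $\bar\cP a_i=f_i$ in $2Q_i$ with zero data on the parabolic boundary. Let $\chi_i$ be a cut-off for $2Q_i$ which equals $1$ on $Q_i$. Then $\sum\chi_ia_i$ is bounded in $X$ and depends causally on $f$. The remainder $f-\bar\cP\sum\chi_ia_i$ involves only $a_i$ and $\nabla a_i$, so it is at most $C\|f\|_Y\rho^{\gamma-3}$.

We may thus assume $|f|\le\rho^{\gamma-3}$. Put $a_1=\mathcal Rf$, so that $\bar\cP a_1=f-ma_1$. By Lemma \ref{spectral}, solve $\bar\cP a^-=ma_1$ on $\{t<0\}$. Put
\[
a_2=\mathcal R\big(1_{\{t<0\}}\,m(a_1+a^-)\big).
\]
The uniqueness in Lemma \ref{massive} gives $a_2=a^-$ for $t<0$. Therefore
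\[
\bar\cP(a_1+a_2)=f-1_{\{t>0\}}\,m(a_1+a_2).
\]
By Lemma \ref{spectral}, solve $\bar\cP a_3=m(a_1+a_2)$ for $t>0$, and extend $a_3$ by zero. Then $a=a_1+a_2+a_3$ has the required properties.
\end{proof}

We now pass to $M$. Let $A_*$ be a smooth connection on $E$. Take normal coordinates at $x_0$ and a trivialization of $E$ near $x_0$. Let $r_0$ be small, and let $\chi$ be a cut-off supported in $B_{2r_0}(x_0)$ with $\chi=1$ on $B_{r_0}(x_0)$ and $|\nabla^j\chi|\le C_jr_0^{-j}$. Write $\bar A$ in the trivialization of $\bar A^-$ and put
\begin{equation}\label{A0}
A^0=\chi\bar A+(1-\chi)A_* .
\end{equation}
For $t<0$ this is a smooth connection on $E$. For $t>0$ it is a smooth connection on the bundle $E^+$ obtained from $E|_{M\setminus\{x_0\}}$ by filling in $x_0$ with the transition function $\sigma$. These bundles form one bundle over
\[
S_\delta=\big(M\times(-\delta,\delta]\big)\setminus\{(x_0,0)\}.
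\]
We define $X$ and $Y$ on $S_\delta$ as before, using $A^0$ and $\rho=(\dist(x,x_0)^2+|t|)^{1/2}$. In normal coordinates $g_{\mu\nu}=\delta_{\mu\nu}+O(|x|^2)$. Hence the error of $A^0$ satisfies $|\nabla^je|\le C_j\rho^{-1-j}$. Near $x_0$ we also have
\begin{equation}\label{diff}
|(\cP-\bar\cP)a|\le C\big(\rho^2|\nabla^2a|+\rho|\nabla a|+|a|\big).
\end{equation}

\begin{lem}\label{inverse}
For all small $\delta$, the operator $\cP$ on $S_\delta$ has a causal right inverse $\cG:Y\to X$, bounded independently of $\delta$. Moreover, there is $b\in X$ with $\cP b=0$, $\|b\|_X=1$, and $b=0$ for $t\le0$.
\end{lem}

\begin{proof}
Let $r_1<r_0$ and $\delta\le r_1^2$. Choose cut-offs $\chi_0,\chi_1$ supported in $B_{r_1}(x_0)$, with $\chi_0=1$ near $x_0$ and $\chi_1=1$ on the support of $\chi_0$. Choose $\chi_2$ vanishing near $x_0$ and equal to $1$ on the support of $1-\chi_0$. Let $\mathcal S$ be the solution operator of $\partial_t+\nabla_{A_*}^*\nabla_{A_*}$ on $M\times(-1,1)$ with zero initial value. Extending $f\in Y$ by zero in time, put
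\[
\cG_0f=\chi_1\bar\cG(\chi_0f)+\chi_2\,\mathcal S\big((1-\chi_0)f\big).
\]
This operator is causal and bounded independently of $\delta$. The difference $\cP\cG_0f-f$ consists of two parts. The first is $\chi_1(\cP-\bar\cP)\bar\cG(\chi_0f)$. By \eqref{diff}, its norm is at most $Cr_1^2\|f\|_Y$. The second part is supported away from $x_0$ and involves at most first derivatives of the two solutions. It is pointwise bounded by $C(r_1)\|f\|_Y$, so its norm on $S_\delta$ is at most $C(r_1)\delta^{1/p}\|f\|_Y$. Fix $r_1$ small, and then take $\delta$ small. We get $\|\cP\cG_0-1\|\le\frac12$. The operator $\cG=\cG_0(\cP\cG_0)^{-1}$ is given by a Neumann series, so it is causal.

Since $\bar A$ is unstable, there are $\lambda\ge1$ and $\varphi\ne0$ with $L_+\varphi=-\lambda\varphi$ and $\|\varphi\|_+<\infty$. By local elliptic estimates, $|\nabla^j\varphi|\le C_je^{-|y|^2/10}$. Put
\[
b_0=\chi_1\,t^{\lambda-1/2}\varphi(x/\sqrt t)\quad\text{for }t>0,\qquad b_0=0\quad\text{for }t\le0 .
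\]
Then $b_0\in X$. Evaluating at $t=\delta$ shows that $\|b_0\|_X\ge c\,\delta^{\lambda-\gamma/2}$. Without the cut-off, $b_0$ is annihilated by $\bar\cP$. So \eqref{diff} gives $|\cP b_0|\le Ct^{\lambda-1/2}e^{-|x|^2/(20t)}$, and therefore $\|\cP b_0\|_Y\le C\delta^{1+\lambda-\gamma/2}$. Hence $b_0-\cG\cP b_0$ is nonzero for small $\delta$. We normalize it to obtain $b$.
\end{proof}

\begin{thm}\label{family}
Let $\epsilon>0$. For all small $\delta$ there are $s_0>0$ and solutions $B_s=A^0+a_s$, $0\le s\le s_0$, of \eqref{DT} which are smooth on $S_\delta$ and satisfy $\|a_s\|_X\le\epsilon$. They coincide for $t\le0$, and they are pairwise distinct. For $t\ge-\delta/2$ they satisfy $|\nabla^jF_{B_s}|\le C\rho^{-2-j}$ for $j=0,1$.
\end{thm}

\begin{proof}
Since $|e|\le C\rho^{-1}$,
\[
\|e\|_Y\le C\sup_{0<R\le C}R^{2-\gamma}\min(1,\delta/R^2)^{1/p}\longrightarrow0\quad\text{as }\delta\to0 .
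\]
Since $\gamma>0$, on the unit ball of $X$ we have
\[
\|\cN(a)-\cN(a')\|_Y\le C(\|a\|_X+\|a'\|_X)\|a-a'\|_X .
\]
We may assume that $\epsilon$ is small. For small $\delta$ and $0\le s\le s_0=\epsilon/2$, the map
\[
a\longmapsto s\,b+\cG\big(-e+\cN(a)\big)
\]
is then a contraction of the ball $\{\|a\|_X\le\epsilon\}$. Its fixed point $a_s$ solves \eqref{DT2}. By causality, the iterates starting from $0$ do not depend on $s$ for $t<0$, and so neither does $a_s$. If $a_s=a_{s'}$, the fixed point equation gives $sb=s'b$, so $s=s'$. Smoothness and the curvature bounds follow from interior estimates on cylinders of size comparable to $\rho$.
\end{proof}

\section{Non-uniqueness of weak solutions in dimension $n\ge5$}

\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1: the initial value.} Call a pair of elements of $\so(l)$ \emph{generic} if only scalar matrices commute with both of them. Since $l\ge5$, the algebra $\so(l)$ is semisimple and has two generators. So the generic pairs form a nonempty Zariski open set, which is open and dense.

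Fix a point $x_1\ne x_0$ and coordinates near it. The given smooth connection can be approximated in $C^\infty$ by connections $A_*$ for which the curvature components $(F_{12},F_{13})$ at $x_1$ form a generic pair. Choose $r_0$ with $2r_0<\dist(x_0,x_1)$, and apply Theorem \ref{family}. At $x_1$ we have $|F_{B_s}-F_{A_*}|\le C\epsilon$. So for small $\epsilon$, the pairs $(F_{12},F_{13})$ of the connections $B_s(t)$ at $x_1$ lie in a compact set of generic pairs.

Put $A_0=B_s(-\delta/2)$. This is a smooth connection on $E$ which does not depend on $s$. A parallel endomorphism commutes with the curvature, so it is scalar. Hence $Ad\,E$ has no nonzero parallel section, which is equivalent to \eqref{IRD}. For $t<0$ we have $|\bar A|+|x||\partial\bar A|\le C|x|^{-1}$. Therefore
\[
\|A_0-A_*\|_{W^{1,q}}\le C\,r_0^{\,n/q-2}+C(r_0)\,\epsilon .
\]
Since $q<n/2$, this is as small as we like if we choose first $r_0$ and then $\epsilon$.

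{\it Step 2: the weak solutions.} We keep the singular time at $t=0$ and work on $[-\delta/2,\delta]$. At the end we translate time and rescale $s$, so that $T=\delta/2$ and $T_1=3\delta/2$.

Put $\psi_s=D_{A^0}^*a_s$. Solve $\partial_tu_s=-u_s\psi_s$ with $u_s(-\delta/2)=1$, and put $A_s=u_s(B_s)$. Then $A_s$ is a smooth solution of \eqref{YMF} on $M\times[-\delta/2,0)$ and on $(M\setminus\{x_0\})\times[-\delta/2,\delta]$. It does not depend on $s$ for $t\le0$. For $t>0$ we can write $u_s(t)=u_s(\delta)u_s^+(t)$, where $u_s^+$ solves the same equation with $u_s^+(\delta)=1$. The transformation $u_s^+$ is smooth on $E^+$ over $M\times(0,\delta]$. So $u_s(\delta)^{-1}$ carries $A_s$ to the smooth solution $u_s^+(B_s)$. This proves (i).

By Theorem \ref{family} and gauge invariance,
\[
|F_{A_s}|\le C\rho^{-2},\qquad|\partial_tA_s|=|D_{A_s}^*F_{A_s}|\le C\rho^{-3}.
\]
Write $r=\dist(x,x_0)$. Integration in time gives $|A_s|\le Cr^{-1}$ and $\int|\partial_tA_s|^2dt\le Cr^{-4}$. Since $r^{-4}$ is integrable for $n\ge5$, dominated convergence yields \eqref{W1}. The same bounds allow us to remove a cut-off around $x_0$. This shows that $F_{A_s}$ is the distributional curvature of $A_s$ and that \eqref{W2} holds.

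The energy identity holds on each side of $t=0$, where $A_s$ is gauge equivalent to a smooth solution. The energy is continuous in $t$, so \eqref{EI} follows. Finally, near $x_0$ we have $F_{B_s}=F_{\bar A}+O(\rho^{\gamma-2})$, and $\bar A$ is not flat for $t<0$. This gives the lower bound in (ii).

{\it Step 3: equivalent solutions are equal.} Write $A=A_s$ and $A'=A_{s'}$. Suppose that, for some $t_1\in(0,\delta]$, the connections $A(t)$ and $A'(t)$ are gauge equivalent for every $t\in(0,t_1]$. They agree at $t=0$. So for each $t\in[0,t_1]$ there is an orthogonal gauge transformation $g_t$ with $g_t(A(t))=A'(t)$, and we take $g_0=1$. The equation $Dg_t=g_tA-A'g_t$, with $D=D_{ref}$, shows that $g_t$ is smooth on $M\setminus\{x_0\}$, locally uniformly in $t$.

Fix $t$. The two families $t'\mapsto g_t(A(t'))$ and $t'\mapsto A'(t')$ solve \eqref{YMF} and agree at $t'=t$. Hence their time derivatives also agree there, and
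\[
g_t(A(t'))-A'(t')=O(|t-t'|^2)\quad\text{in }C^1_{loc}(M\setminus\{x_0\}).
\]
The transformation $v=g_{t'}g_t^{-1}$ carries the first of these connections to the second. Thus $[v,F_{A'(t')}]$ and $D_{A'(t')}v$ are both $O(|t-t'|^2)$. By Step 1, the first estimate gives $v(x_1)=\pm1+O(|t-t'|^2)$. The second extends this to compact subsets of the connected set $M\setminus\{x_0\}$. Subdividing $[0,t]$ into shorter and shorter intervals, we find $g_t=\pm1$. Therefore $A=A'$ on $[0,t_1]$.

{\it Step 4: equal solutions have equal parameters.} Write $a=a_s$ and $a'=a_{s'}$, with the corresponding $\psi$ and $\psi'$. Put $v=u_{s'}^{-1}u_s$. By Step 3, $B_{s'}=v(B_s)$ on $[0,t_1]$, and $v=1$ at $t=0$. With $\nabla=\nabla_{A^0}$, we therefore have
\[
\nabla v=va-a'v,\qquad\partial_tv=\psi'v-v\psi .
\]
For $t>0$ the transformation $v$ intertwines two smooth connections on $E^+$, so it extends smoothly over $x_0$. Apply $\nabla^*$ to the first equation and add the second. The terms containing $\psi$ and $\psi'$ cancel, and we get
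\[
\partial_tv+\nabla^*\nabla v=\sum_\mu\big(a'_\mu\nabla_\mu v-\nabla_\mu v\;a_\mu\big).
\]
Since $|a|+|a'|\le C\rho^{\gamma-1}\le Ct^{(\gamma-1)/2}$, it follows that
\[
\frac d{dt}\int_M|v-1|^2\,dv_g\le C\,t^{\gamma-1}\int_M|v-1|^2\,dv_g .
\]
The factor $t^{\gamma-1}$ is integrable at $0$, and $v(t)\to1$ in $L^2$ as $t\downarrow0$. By Gronwall's inequality $v=1$, so $a=a'$ on $[0,t_1]$. On $[t_1,\delta]$, both $a$ and $a'$ are smooth solutions of the parabolic system \eqref{DT2} on the closed manifold $M$, so they agree there as well. By Theorem \ref{family}, $s=s'$. This proves (iii).
\end{proof}

\end{document}
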